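\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,bm,natbib}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\diag}{\mathrm{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Negative dependence in the random-cluster model with $q<1$: adjacent edges, wired limits and forests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The random-cluster measure with $q<1$ is conjectured to be negatively associated, as are its limits, the random forest and the random connected subgraph. We prove this for the edges incident with any one vertex, on every finite graph and for all edge weights. These edges also satisfy full negative regression dependence and both tail dependence properties. In particular, adjacent edges are always negatively correlated. The same method shows that, on every infinite connected locally finite graph, the wired random-cluster measures with $0<q<1$ and the wired forest measures converge to tail-trivial limits. For arbitrary pairs of edges in a random forest, we lower the bound on the correlation ratio from $2$ to $4/3$, and we prove negative correlation on all complete graphs. The conjecture for non-adjacent edges of a general graph remains open.
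\medskip

\noindent \textbf{MSC2000 subject classification}: Primary 60E15; Secondary 60K35, 82B20.
\end{abstract}

\section{Introduction}

Negative dependence describes random variables that compete with one another. Its standard forms include \emph{negative association} (NA), \emph{full negative regression dependence} (full NRD), and \emph{negative left-tail} and \emph{right-tail dependence} (NLTD and NRTD); see \citet{JP83},\ \citet{DR98} and \citet{Pem00}. The counterexamples of \citet{SH26} show that full NRD implies none of the other three, and \citet{SH26} also prove that the two tail implications do hold for binary variables. One reason to study such implications is that negative dependence is hard to verify in concrete models. A leading example is the random-cluster model with cluster weight $q<1$, which is among those that led \citet{Pem00} to ask for a general theory. Section \ref{sec:def} gives the definitions.

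The edge indicators of this model are conjectured to be NA \citep{Pem00,Gri06,KN10}. The spanning tree limit is NA by \citet{FM92}. For the forest limit, even pairwise negative correlation is a conjecture \citep{Kah00,GW04}. Pairwise negative correlation has been established for small graphs \citep{GW04}, for series-parallel graphs \citep{SW08,Wag08}, and for forests on sufficiently large complete graphs \citep{Sta11,CR26}. \citet{Hua23} treats adjacent edges of forests when the edge weight is large, \citet{TZ26} study regular graphs of high degree, and \citet{Par26} studies wired trees. For arbitrary graphs and weights, the best result we know, even for adjacent edges, is that two edges are both present with at most twice the product of their probabilities \citep{BH20}; see also \citet{HSW22}. For lack of correlation inequalities, infinite-volume measures at general parameters have been constructed only along subsequences \citep{Gri06,BCHS21,HH24}.

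This paper proves three results. First, the edges incident with a vertex are NA, full NRD, NLTD and NRTD, for every graph, all weights and every $0<q\le1$. The same is true for forests and for connected subgraphs (Theorem \ref{thm:star}). This settles the negative correlation conjectures for all pairs of adjacent edges. The mechanism is an exact rewriting of the partition function as a sum over disjoint vertex sets with negative weights. Its logarithm then has a convergent expansion in which all coefficients have the same sign.

Second, the wired infinite-volume limit exists on every connected locally finite graph, for all weights, both for $0<q<1$ and for forests. It does not depend on the exhaustion and is tail trivial (Theorem \ref{thm:wired}). Third, for forests we obtain results on arbitrary pairs of edges: the factor $2$ can be replaced by $4/3$ on every graph, and by $1$ on every complete graph with equal edge weights (Theorems \ref{thm:forest} and \ref{thm:complete}).

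Several ideas come from earlier work. The sign pattern for sums over disjoint sets with negative weights is that of \citet{She85} and \citet{SS05}. For $q=0$, a related sum underlies the cluster-popping algorithm \citep{GP14,GJ19}. The passage from correlations to NA uses the induction of \citet{FM92}. The factor $4/3$ comes from combining the fermionic formula of \citet{CJSSS04} with a lemma of \citet{LS81}.

Section \ref{sec:def} fixes notation and gives a criterion for NA. Section \ref{sec:star} derives the expansion and treats the edges at a vertex. Section \ref{sec:wired} constructs the wired limit, and Section \ref{sec:forest} deals with forests.

\section{Definitions and conventions}\label{sec:def}

Increasing and decreasing are meant in the weak sense, and we condition only on events of positive probability. For $\bm X=(X_1,\ldots,X_n)$, write $\bm X_I=(X_i,\,i\in I)$.

\begin{definition}
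{\rm \citep{JP83,DR98,Pem00}} In the following, $I,J$ range over disjoint index sets and $f,g$ over bounded increasing functions. The vector $\bm X$ is
\begin{itemize}
\item[{\rm (1)}] {\rm NA} if $\Cov(f(\bm X_I),g(\bm X_J))\le0$;
\item[{\rm (2)}] conditionally {\rm NA (CNA)} if it is {\rm NA} and remains so given the values of any set of coordinates;
\item[{\rm (3)}] full {\rm NRD} if $\E[f(\bm X_I)\mid \bm X_J=\bm x_J]$ is decreasing in $\bm x_J$;
\item[{\rm (4)}] {\rm NLTD}, respectively {\rm NRTD}, if {\rm (3)} holds with the conditioning event $\bm X_J\le\bm x_J$, respectively $\bm X_J>\bm x_J$.
\end{itemize}
\end{definition}

Let $G=(V,E)$ be a finite graph with edge weights $w_e>0$. Parallel edges and loops are allowed, and $G$ need not be connected. In formulas we also allow $w_e=0$, which amounts to deleting $e$. For $A\subseteq E$, put $w^A=\prod_{e\in A}w_e$, and let $k(A)$ be the number of components of $(V,A)$.

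\begin{definition}
The random-cluster measure with parameter $q>0$ is the law of a random set $\omega\subseteq E$ with
$$
 \P(\omega=A)=\frac{q^{k(A)}w^A}{Z_G(q,w)},\qquad Z_G(q,w)=\sum_{A\subseteq E}q^{k(A)}w^A .
$$
The forest measure gives acyclic sets $A$ probability proportional to $w^A$. For connected $G$, the connected subgraph measure does the same for the sets with $k(A)=1$.
\end{definition}

Edges of $\omega$ are called open, and $X_e$ is the indicator that $e$ is open. We use three standard facts \citep{Gri06}.
\begin{itemize}
\item As $q\downarrow0$, the random-cluster measure with weights $qw$ tends to the forest measure. With weights $w$, it tends to the connected subgraph measure.
\item Conditioning on $X_e=0$ or $X_e=1$ gives the same model on the deletion $G\setminus e$ or the contraction $G/e$.
\item The state of a loop is independent of all other edges.
\end{itemize}

Let $D(i,j)$ be the probability that the vertices $i$ and $j$ are \emph{not} joined by an open path. Adding an edge $ij$ to $A$ lowers $k(A)$ by one if $i$ and $j$ are not joined in $A$, and leaves it unchanged otherwise. For $e=ij$, it follows that
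\begin{equation}\label{eq:marginal}
 \P(X_e=1)=\frac{w_e}{1+w_e}\Big(1+\frac{1-q}{q}D(i,j)\Big)
 \qquad\text{and}\qquad \P(X_e=1)=w_eD(i,j)
\end{equation}
for the random-cluster measure and the forest measure, respectively.

The next criterion reduces NA to two covariance inequalities. Its proof follows the method of \citet{FM92}; compare the argument for almost exchangeable measures in \citet{KN10}.

\begin{lemma}\label{lem:criterion}
Let $\bm X$ have a strictly positive mass function on $\{0,1\}^n$, and let $N=\sum_iX_i$. Suppose that
\begin{equation}\label{eq:two}
 \Cov(X_i,X_j)\le0\quad(i\ne j),\qquad \Cov(X_i,N)\ge0
\end{equation}
for all $i,j$, and that the same holds given the values of any set of coordinates. Then $\bm X$ is {\rm CNA} and full {\rm NRD}.
\end{lemma}

\begin{proof}
We show by induction on $n$ that (a) $\Cov(f,N)\ge0$ for every increasing $f=f(\bm X)$, and (b) $\bm X$ is NA. Both are clear for $n=1$, so let $n\ge2$. Since $X_i$ is binary,
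\begin{equation}\label{eq:total}
 \Cov(f,g)=\E[\Cov(f,g\mid X_i)]+\frac{\Cov(f,X_i)\,\Cov(g,X_i)}{\Var(X_i)} .
\end{equation}

(a) Put $c_i=\Cov(f,X_i)$ and $r_i=\Cov(N,X_i)/\Var(X_i)$. By \eqref{eq:two}, $0\le r_i\le1$. Taking $g=N$ in \eqref{eq:total} and using the induction hypothesis gives $\sum_jc_j\ge c_ir_i$ for every $i$. If all $c_j$ were negative, we would have $\sum_jc_j<c_1\le c_1r_1$. Hence some $c_i\ge0$, and $\Cov(f,N)=\sum_jc_j\ge0$.

(b) First let $f$ be increasing and not depend on $X_i$. By (a) for the law given $X_i=1$, there is $j\ne i$ with $\Cov(f,X_j\mid X_i=1)\ge0$. Write $m_{ab}=\E[f\mid X_i=a,X_j=b]$ and $\pi_a=\P(X_j=1\mid X_i=a)$. Then $m_{11}\ge m_{10}$ by the choice of $j$, $\pi_1\le\pi_0$ by \eqref{eq:two}, and $m_{1b}\le m_{0b}$ by induction. Thus
$$
 \pi_1m_{11}+(1-\pi_1)m_{10}\le\pi_0m_{11}+(1-\pi_0)m_{10}\le\pi_0m_{01}+(1-\pi_0)m_{00},
$$
that is, $\Cov(f,X_i)\le0$.

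Now let $f,g$ be increasing functions of disjoint nonempty blocks $I,J$. By (a) and the preceding paragraph, some $i\in I$ has $\Cov(f,X_i)\ge0$, while $\Cov(g,X_i)\le0$. The second term on the right of \eqref{eq:total} is therefore nonpositive, and so is the first by induction. This proves (b).

The hypotheses pass to conditional laws, so $\bm X$ is CNA. Full NRD follows by raising the coordinates of $\bm x_J$ one at a time.
\end{proof}

\section{The edges at a vertex are NA and full NRD}\label{sec:star}

\subsection{An expansion with a fixed sign}\label{sec:expansion}

In this subsection, $0<q<1$ and $G$ has no loops. Fix a root $o\in V$ and put $U=V\setminus\{o\}$. For $S\subseteq V$, let $E(S)$ be the set of edges with both ends in $S$. For $W\subseteq U$, let $G_W$ be obtained by identifying all vertices outside $W$ with $o$ and discarding the resulting loops. In particular, $G_U=G$.

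For nonempty $C\subseteq U$, define the polynomial
\begin{equation}\label{eq:activity}
 a_C(w)=-\sum_{\substack{H\subseteq E(C)\\ (C,H)\ \text{connected}}}w^H\,Z_{(C,H)}(q-1,\,1+w).
\end{equation}
Here the polynomial $Z_{(C,H)}$ is evaluated at the negative number $q-1$ and the edge weights $1+w_e$. Introduce variables $x=(x_v,\,v\in U)$, write $x^C=\prod_{v\in C}x_v$, and set
\begin{equation}\label{eq:Xi}
 \Xi_W(x,w)=\sum_{\mathcal C}\ \prod_{C\in\mathcal C}\big(-a_C(w)\,x^C\big),
\end{equation}
where $\mathcal C$ runs over all families of pairwise disjoint nonempty subsets of $W$. The empty family contributes $1$. The weights of edges incident with $o$ do not occur in this polynomial.

\begin{lemma}\label{lem:polymer}
Each $a_C$ has nonnegative coefficients as a polynomial in $w$. Moreover, let $x_v(w)=\prod_{e\ni v}(1+w_e)^{-1}$, the product being over all edges of $G$ at $v$. Then, for every $W\subseteq U$,
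\begin{equation}\label{eq:polymer}
 Z_{G_W}(q,w)=q\ \Xi_W(x(w),w)\prod_{e\in E(G_W)}(1+w_e).
\end{equation}
\end{lemma}

\begin{proof}
For a connected graph $K$, possibly with loops, put $T_K=Z_K(q-1,1+w)/(q-1)$. If $K$ has no edges, then $T_K=1$. Otherwise, deletion and contraction of an edge $e$ give
$$
 T_K=\begin{cases}
 (2+w_e)\,T_{K\setminus e}, & e\text{ a loop},\\
 (q+w_e)\,T_{K/e}, & e\text{ a bridge},\\
 T_{K\setminus e}+(1+w_e)\,T_{K/e}, & \text{otherwise}.
 \end{cases}
$$
The bridge factor is $(q-1)+(1+w_e)$. All graphs on the right are connected, so $T_K$ has nonnegative coefficients by induction. The same is then true of $a_C=(1-q)\sum_Hw^HT_{(C,H)}$.

Passing from $G$ to $G_W$ changes neither $x_v(w)$ for $v\in W$ nor $a_C$ for $C\subseteq W$. It therefore suffices to prove \eqref{eq:polymer} for $W=U$. In $Z_G$, write $q=1+(q-1)$ for each component not containing $o$, and expand. Let $S$ be the union of the components that receive $q-1$. The edges from $S$ to $V\setminus S$ are closed and those inside $V\setminus S$ are unconstrained. Writing $G[S]=(S,E(S))$, we get
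$$
 Z_G(q,w)=q\sum_{S\subseteq U}Z_{G[S]}(q-1,w)\prod_{e\in E(V\setminus S)}(1+w_e).
$$
The product $x(w)^S$ contains $(1+w_e)^{-1}$ once for each end of $e$ in $S$. Hence
\begin{equation}\label{eq:step}
 \frac{Z_G(q,w)}{q\prod_{e\in E}(1+w_e)}=\sum_{S\subseteq U}x(w)^S\,Z_{G[S]}(q-1,w)\prod_{e\in E(S)}(1+w_e).
\end{equation}
For $A\subseteq E(S)$, we have
$$
 w^A\prod_{e\in E(S)}(1+w_e)=\prod_{e\in A}(1+w_e)\sum_{H:\,A\subseteq H\subseteq E(S)}w^H .
$$
Insert this in the sum over $A$ that defines $Z_{G[S]}$, and exchange the sums over $A$ and $H$. This yields
$$
 Z_{G[S]}(q-1,w)\prod_{e\in E(S)}(1+w_e)=\sum_{H\subseteq E(S)}w^HZ_{(S,H)}(q-1,1+w).
$$
Each summand factors over the components of $(S,H)$. Grouping by the vertex sets of these components turns \eqref{eq:step} into \eqref{eq:Xi}.
\end{proof}

Treat $x$ and $w$ as independent variables, and let
$$
 \Omega=\{(x,w)\ge0:\ \Xi_W(x,w)>0\text{ for all }W\subseteq U\}.
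$$
By \eqref{eq:polymer}, $(x(w),w)\in\Omega$ for every $w\ge0$. Call a function on $\Omega$ a \emph{positive series} if it equals, throughout $\Omega$, a convergent power series in $(x,w)$ with nonnegative coefficients. Since $\Omega$ is open in the nonnegative orthant, such a series may be differentiated term by term on $\Omega$.

For $v\in W\subseteq U$, define $u_{W,v}$ by
\begin{equation}\label{eq:u}
 \Xi_W=(1-u_{W,v})\,\Xi_{W\setminus\{v\}},
\end{equation}
and put $L_W=-\log\Xi_W$. The following is the alternating-sign property of \citet{SS05} in our setting.

\begin{lemma}\label{lem:positive}
On $\Omega$, we have $u_{W,v}<1$, and $u_{W,v}$ is $x_v$ times a positive series that does not involve $x_v$. Furthermore, $L_U-L_W$ is a positive series for every $W\subseteq U$.
\end{lemma}

\begin{proof}
The bound $u_{W,v}<1$ follows from \eqref{eq:u}. Separating in \eqref{eq:Xi} the set that contains $v$, if there is one, gives
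$$
 u_{W,v}=\sum_{C:\,v\in C\subseteq W}a_C(w)\,x^C\,\frac{\Xi_{W\setminus C}}{\Xi_{W\setminus\{v\}}}.
$$
We use induction on $|W|$. By \eqref{eq:u}, each ratio on the right is a product, possibly empty, of factors $(1-u_{W',v'})^{-1}=\sum_{r\ge0}u_{W',v'}^r$ with $W'\subseteq W\setminus\{v\}$. By induction, $u_{W',v'}$ is a positive series with values in $[0,1)$. These factors are thus positive series, and they do not involve $x_v$. Lemma \ref{lem:polymer} completes the induction. Finally, $L_U-L_W$ is a sum of terms $-\log(1-u_{W',v'})=\sum_{r\ge1}u_{W',v'}^r/r$.
\end{proof}

\subsection{Negative association at a vertex}

\begin{theorem}\label{thm:star}
Consider the random-cluster measure with $0<q\le1$, the forest measure, or the connected subgraph measure, on a finite graph with arbitrary weights. Let $F$ be a set of edges incident with a common vertex. Then $\bm X_F$ is {\rm CNA}, full {\rm NRD}, {\rm NLTD} and {\rm NRTD}. In particular,
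\begin{equation}\label{eq:nc}
 \P(X_e=X_f=1)\le\P(X_e=1)\,\P(X_f=1)
\end{equation}
for any two distinct edges $e,f$ that share a vertex. These conclusions also hold given the states of any other edges.
\end{theorem}

\begin{proof}
For $q=1$ the edges are independent. Let $0<q<1$, and take the common vertex as the root $o$. We verify \eqref{eq:two} for $\bm X_F$ and $N=\sum_{f\in F}X_f$. Loops are independent of the other edges, so they may be removed for this purpose. We regard the weights outside $F$ as fixed.

Fix $e=ov\in F$. The weight $w_e$ enters $\Xi_U(x(w),w)$ only through the factor $(1+w_e)^{-1}$ of $x_v(w)$. By Lemma \ref{lem:positive}, the quantity
$$
 b=(1+w_e)\,u_{U,v}(x(w),w)
$$
does not depend on $w_e$. Taking $w_e=0$ shows that $b<1$ for all nonnegative values of the other weights. Also, $b$ is a convergent sum, with nonnegative coefficients, of terms
\begin{equation}\label{eq:terms}
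 \prod_{f\in F\setminus\{e\}}(1+w_f)^{-n_f},\qquad n_f\in\{0,1,2,\ldots\}.
\end{equation}
By \eqref{eq:polymer} and \eqref{eq:u}, $Z_G(q,w)$ equals $1-b+w_e$ times a positive factor that does not depend on $w_e$. Therefore
\begin{equation}\label{eq:odds}
 \frac{\P(X_e=1)}{\P(X_e=0)}=\frac{w_e}{1-b}.
\end{equation}
We apply the identity $\Cov(X_e,X_f)=w_f\,\partial\P(X_e=1)/\partial w_f$ twice.

For $f\in F\setminus\{e\}$, the terms \eqref{eq:terms} are decreasing in $w_f$. Hence \eqref{eq:odds} is decreasing in $w_f$, and $\Cov(X_e,X_f)\le0$.

Next, multiply all weights in $F$ by $s\ge0$, and write $b(s)$ for the resulting value of $b$. Each term \eqref{eq:terms} is a log-convex function of $s$, so $b(s)$ is convex. Thus $1-b(s)$ is concave and positive on $[0,\infty)$, and consequently $(1-b(s))/s$ is decreasing. The odds $sw_e/(1-b(s))$ are therefore increasing in $s$. Differentiation at $s=1$ gives $\Cov(X_e,N)\ge0$.

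After deleting or contracting any edges, the remaining edges of $F$ are still incident with a common vertex. Hence \eqref{eq:two} holds under every conditioning, and Lemma \ref{lem:criterion} shows that $\bm X_F$ is CNA and full NRD. The same observation proves the last assertion of the theorem.

The inequalities defining CNA and full NRD pass to limits whenever the conditioning events have positive limiting probability. This covers forests and connected subgraphs. Finally, a binary full NRD vector is NLTD and NRTD \citep[Proposition 3.2]{SH26}.
\end{proof}

The theorem also gives inequalities for some edges that are far apart.

\begin{proposition}\label{prop:face}
The following hold for each of the measures in Theorem {\rm\ref{thm:star}}.
\begin{itemize}
\item[{\rm (1)}] If $G$ is a connected plane graph and $F$ is the set of edges on the boundary of a face, then $\bm X_F$ is {\rm CNA}.
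\item[{\rm (2)}] If $S,T$ are the edge sets of two connected subgraphs with a common vertex and no common edge, then $\P(S\cup T\subseteq\omega)\le\P(S\subseteq\omega)\,\P(T\subseteq\omega)$.
\end{itemize}
\end{proposition}

\begin{proof}
By taking limits, it suffices to consider $0<q\le1$.

(1) The vector $(1-X_e)$ has the random-cluster law on the dual graph, with parameter $q$ and weights $q/w_e$ \citep[Section 6.1]{Gri06}. The edges dual to $F$ share a vertex, and reflecting all coordinates preserves CNA.

(2) Order each of $S,T$ so that every edge meets the common vertex or an earlier edge of the same set. Let $P_{k,l}$ be the probability that the first $k$ edges of $S$ and the first $l$ edges of $T$ are open. After the first $k-1$ and $l-1$ edges are contracted, the next two edges share a vertex. Thus $P_{k,l}P_{k-1,l-1}\le P_{k,l-1}P_{k-1,l}$ by \eqref{eq:nc}. Multiply these inequalities over $1\le k\le|S|$ and $1\le l\le|T|$.
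\end{proof}

\section{The wired limit exists}\label{sec:wired}

Throughout this section, the model is either the random-cluster measure with $0<q<1$ or the forest measure. For a finite graph $G$ with root $o$, define
$$
 g_G(i,j)=D(i,o)+D(j,o)-D(i,j).
$$
This plays the role of a Green function. It lies in $[0,2]$, vanishes if $i=o$ or $j=o$, and determines $D$ through
\begin{equation}\label{eq:Dg}
 D(i,j)=\tfrac12\,g_G(i,i)+\tfrac12\,g_G(j,j)-g_G(i,j).
\end{equation}
Monotonicity of $D(i,j)$ under wiring would involve non-adjacent edges. The expansion gives monotonicity of $g$, which is enough.

\begin{lemma}\label{lem:green}
If $i,j\in W\subseteq V\setminus\{o\}$, then $g_{G_W}(i,j)\le g_G(i,j)$.
\end{lemma}

\begin{proof}
The forest case follows by a limit, so let $0<q<1$, remove loops, and put $\kappa=(1-q)/q$. Add a new edge of weight $t\ge0$ between distinct vertices $i,j\in V$. The derivative of $\log Z_G$ at $t=0$ is $1+\kappa D(i,j)$. By \eqref{eq:polymer},
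$$
 \frac{d}{dt}\,L_U(x(w),w)\Big|_{t=0}=-\kappa D(i,j).
$$
If $j=o$, then $t$ enters only through $x_i(w)$, and the left side is $-x_i\partial_{x_i}L_U$. If $i,j\in U$, the left side is $(\partial_t-x_i\partial_{x_i}-x_j\partial_{x_j})L_U$, where $\partial_t$ is taken with $x$ fixed. Hence, at $x=x(w)$ and $t=0$,
$$
 \kappa\,g_G(i,i)=2x_i\partial_{x_i}L_U,\qquad \kappa\,g_G(i,j)=\partial_tL_U\quad(i\ne j\text{ in }U).
$$
The same formulas hold for $G_W$, with $L_W$ in place of $L_U$. By Lemma \ref{lem:positive}, applied to the graph with the new edge, all partial derivatives of $L_U-L_W$ are nonnegative.
\end{proof}

Now let $\mathbb G$ be an infinite connected locally finite graph with positive edge weights. Let $V_1\subseteq V_2\subseteq\cdots$ be finite sets exhausting its vertices, and let $E_n$ be the set of edges with an end in $V_n$. The wired graph $G_n$ has edge set $E_n$, with all vertices outside $V_n$ identified to a root $o$. Denote its measure by $\P_n$.

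\begin{theorem}\label{thm:wired}
The measures $\P_n$ converge weakly. The limit does not depend on the exhaustion, is invariant under all weight-preserving automorphisms of $\mathbb G$, and has a trivial tail $\sigma$-field.
\end{theorem}

\begin{proof}
For $m>n$, let $\xi$ denote the configuration on $E_m\setminus E_n$. For a finite edge set $S$, put $A_S=\{S\subseteq\omega\}$. We claim that, as $n\to\infty$,
\begin{equation}\label{eq:claim}
 \varepsilon_n(S):=\sup_{m>n}\ \E_m\big|\P_m(A_S\mid\xi)-\P_n(A_S)\big|\longrightarrow0.
\end{equation}

Given $\xi$, the edges of $E_n$ follow the model on the graph $G^\xi$ obtained from $G_m$ by contracting the open edges of $\xi$ and deleting the closed ones. Its root is the image of $o$. Identifying all vertices outside $V_n$, in either $G_m$ or $G^\xi$, gives $G_n$. For $i,j\in V_n$, Lemma \ref{lem:green} shows that $g_{G_n}(i,j)$ is increasing in $n$, hence convergent, and that $g_{G^\xi}(i,j)\ge g_{G_n}(i,j)$. Since $g$ is a linear combination of probabilities, $\E_m[g_{G^\xi}(i,j)]=g_{G_m}(i,j)$. Therefore
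$$
 \E_m\big|g_{G^\xi}(i,j)-g_{G_n}(i,j)\big|=g_{G_m}(i,j)-g_{G_n}(i,j)\longrightarrow0,
$$
uniformly in $m>n$. By \eqref{eq:Dg} and \eqref{eq:marginal}, this proves \eqref{eq:claim} for $|S|=1$, on every graph $\mathbb G$.

Suppose that \eqref{eq:claim} holds for $S$, and let $e\notin S$. Take $n$ so large that $V_n$ contains all ends of the edges in $S\cup\{e\}$. In the forest case we may assume that $S$ is acyclic, since otherwise $\varepsilon_n(S\cup\{e\})=0$. Conditioning $\P_n$ on $A_S$ gives the wired measure $\P_n'$ for the graph $\mathbb G/S$. Thus
\begin{align*}
 \big|\P_m(A_{S\cup\{e\}}\mid\xi)-\P_n(A_{S\cup\{e\}})\big|
 \le{}&\P_m(A_S\mid\xi)\,\big|\P'_m(X_e=1\mid\xi)-\P'_n(X_e=1)\big|\\
 &+\big|\P_m(A_S\mid\xi)-\P_n(A_S)\big|.
\end{align*}
The $\P_m$-expectation of the first term on the right is
$$
 \P_m(A_S)\ \E'_m\big|\P'_m(X_e=1\mid\xi)-\P'_n(X_e=1)\big|.
$$
It tends to zero, uniformly in $m>n$, by the one-edge case on $\mathbb G/S$. This proves \eqref{eq:claim} by induction on $|S|$.

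For any event $B$ determined by $\xi$, we obtain
\begin{equation}\label{eq:mixing}
 \big|\P_m(A_S\cap B)-\P_n(A_S)\,\P_m(B)\big|\le\varepsilon_n(S).
\end{equation}
Taking $B$ to be the whole space shows that $\P_n(A_S)$ is a Cauchy sequence. By inclusion--exclusion, $\P_n$ converges weakly to a measure $\P_\infty$. Any two exhaustions have subsequences that interlace to form a third exhaustion, so they have the same limit. Invariance under automorphisms follows.

Letting $m\to\infty$ gives \eqref{eq:mixing} for $\P_\infty$ and all cylinder events $B$ outside $E_n$. By approximation, it holds for all events determined outside $E_n$. If $B$ is a tail event, we may now let $n\to\infty$ to get $\P_\infty(A_S\cap B)=\P_\infty(A_S)\P_\infty(B)$. The events $A_S$ form a generating $\pi$-system. Hence $B$ is independent of itself, and $\P_\infty(B)\in\{0,1\}$.
\end{proof}

\section{Arbitrary pairs of edges in random forests}\label{sec:forest}

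In this section, $\P$ is the forest measure on a finite graph $G$, which we may take to have no loops. Write $\Phi_G=\sum_Aw^A$, where $A$ runs over forests. The trees of a forest include its isolated vertices.

\subsection{A bound for all graphs}

A polynomial is \emph{stable} if it does not vanish when all its variables lie in the open upper half-plane. A binary vector is \emph{strongly Rayleigh} if its generating polynomial is stable; this property is stronger than CNA \citep{BBL09}. We use three facts, for which see \citet{Wag11}. In each, the resulting polynomial is stable or identically zero.
\begin{itemize}
\item[(S1)] Form $\det(B_0+\sum_kz_kB_k)$, where $B_0$ is real symmetric and the other $B_k$ are positive semidefinite.
\item[(S2)] Give a real value to a variable of a stable polynomial.
\item[(S3)] Apply $1-w\,\partial_{z_i}\partial_{z_j}$, with $w\ge0$, to a stable polynomial \citep{LS81}.
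\end{itemize}

For a $V\times V$ matrix $Y$ and a forest $A$, let $Y_A$ be the matrix indexed by the trees of $A$, with entries $(Y_A)_{T,T'}=\sum_{i\in T,\,j\in T'}Y_{ij}$. For $\varphi\in\R^V$, define $\varphi_A$ similarly by $\varphi_A(T)=\sum_{i\in T}\varphi_i$. Let $\delta_i$ be the unit vector at $i$.

\begin{lemma}\label{lem:stable}
Let $\varphi^1,\ldots,\varphi^r\in\R^V$ and $R=\sum_ks_k\varphi^k(\varphi^k)^\top$. Then
$$
 Q(s_1,\ldots,s_r)=\sum_{A\ \mathrm{forest}}w^A\det(I+R_A)
$$
is stable, where $I$ is the identity matrix of the same size as $R_A$.
\end{lemma}

\begin{proof}
Let $\Delta=\sum_{e=ij}w_e(\delta_i-\delta_j)(\delta_i-\delta_j)^\top$ be the weighted Laplacian. We claim that
\begin{equation}\label{eq:fermion}
 Q=\Big[\prod_{e=ij}(1-w_e\partial_{z_i}\partial_{z_j})\ \det(\Delta+R+\diag(z))\Big]_{z=(1,\ldots,1)}.
\end{equation}
This is a form of the formula of \citet{CJSSS04}, and we include a proof. Since $Q(0)=\Phi_G>0$, the lemma then follows from (S1)--(S3).

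Put $Y=R+\diag(z)$. The determinant $\det(\Delta+Y)$ is affine in each $w_e$. The coefficient of $w_e$ is the determinant obtained by merging, through addition, the rows and the columns of the two ends of $e$. Iteration gives
$$
 \det(\Delta+Y)=\sum_{B\ \mathrm{forest}}w^B\det Y_B .
$$
The variables $z_i$ enter $Y_B$ only through the diagonal sums $\sum_{i\in T}z_i$. Expand the operator in \eqref{eq:fermion} as a sum over edge sets $M$. The term for $M$ annihilates $\det Y_B$ unless the $2|M|$ ends of its edges lie in distinct trees of $B$. In that case, $A=B\cup M$ is a forest with at most one edge of $M$ in each tree. The contribution of $(B,M)$ is $(-1)^{|M|}w^A$ times the principal minor of $Y_A$ on the trees that contain no edge of $M$.

Fix $A$, and let $\ell_T$ be the number of edges of its tree $T$. The sum of the contributions over $M\subseteq A$ is $w^A\det(Y_A-\diag(\ell_T))$. A tree has $\ell_T+1$ vertices, so at $z=(1,\ldots,1)$ this is $w^A\det(I+R_A)$.
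\end{proof}

\begin{theorem}\label{thm:forest}
Under the forest measure on any finite weighted graph, the indicators of the edges at a vertex are strongly Rayleigh. Moreover, for any two distinct edges $e,f$,
$$
 \P(X_e=X_f=1)\le\tfrac43\,\P(X_e=1)\,\P(X_f=1).
$$
\end{theorem}

\begin{proof}
Let $oi_1,\ldots,oi_r$ be the edges at $o$, with weights $s_1,\ldots,s_r$. A forest of $G$ consists of a forest $A$ of $G-o$ and at most one edge from $o$ to each tree of $A$. Hence
$$
 \Phi_G=\sum_Aw^A\prod_T\Big(1+\sum_{k:\,i_k\in T}s_k\Big).
$$
This is the polynomial of Lemma \ref{lem:stable} for $G-o$ and $\varphi^k=\delta_{i_k}$, which proves the first assertion.

For the second, write $e=ab$ and $f=cd$. Apply Lemma \ref{lem:stable} to $G$ with the vectors $\varphi=\delta_a-\delta_b$ and $\chi=\delta_c-\delta_d$. Then
$$
 \frac{Q(s,t)}{\Phi_G}=1+s\,\E\|\varphi_\omega\|^2+t\,\E\|\chi_\omega\|^2+st\,\E\Gamma,
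 \qquad \Gamma=\|\varphi_\omega\|^2\|\chi_\omega\|^2-\langle\varphi_\omega,\chi_\omega\rangle^2\ge0.
$$
A stable real polynomial $1+\alpha s+\beta t+\gamma st$ satisfies $\gamma\le\alpha\beta$. Otherwise its zero $t=-(1+\alpha s)/(\beta+\gamma s)$ would lie in the upper half-plane whenever $s$ does. Since $\E\|\varphi_\omega\|^2=2D(a,b)$ and $\E\|\chi_\omega\|^2=2D(c,d)$, we obtain $\E\Gamma\le4D(a,b)D(c,d)$.

Let $B$ be the event that $e,f\notin\omega$ and $\omega\cup\{e,f\}$ is a forest. On $B$, each of $\varphi_\omega,\chi_\omega$ has one entry $1$, one entry $-1$ and no other nonzero entry, and their supports are different. Thus $\Gamma\ge3$ on $B$, and $3\,\P(B)\le4D(a,b)D(c,d)$. Multiply by $w_ew_f$, and use \eqref{eq:marginal} together with $\P(X_e=X_f=1)=w_ew_f\P(B)$.
\end{proof}

\subsection{Complete graphs}

On complete graphs, an induction reduces non-adjacent edges to adjacent ones. It requires a class of weights that is closed under contraction.

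\begin{theorem}\label{thm:complete}
Give the complete graph $K_n$ the weights $w_{ij}=m_im_j$, where $m_1,\ldots,m_n>0$. Then the forest measure satisfies \eqref{eq:nc} for every pair of distinct edges. In particular, this holds for every $n$ and every constant edge weight.
\end{theorem}

\begin{proof}
We use induction on $n$. Theorem \ref{thm:star} covers adjacent edges, and hence $n\le3$. Let $e=ab$ and $f$ have no common vertex, and put $m=m_a+m_b$. In a forest measure, parallel edges may be merged by adding their weights. Thus $G/e$ is a complete graph with weights of the same form, in which the new vertex $v$ has mass $m$.

Let $A$ run over the forests on $V\setminus\{a,b\}$, and put $M_T=\sum_{i\in T}m_i$ for each tree $T$ of $A$. In a forest of $G\setminus e$, at most one tree of $A$ is attached to both $a$ and $b$. Therefore
\begin{align*}
 \Phi_{G/e}&=\sum_Aw^A\prod_T(1+mM_T),\\
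 \Phi_{G\setminus e}&=\sum_Aw^A\Big(\prod_T(1+mM_T)\Big)\Big(1+\sum_T\frac{m_am_bM_T^2}{1+mM_T}\Big).
\end{align*}
Let $N_v$ be the number of open edges at $v$ in $G/e$. Its conditional mean given $A$ is $\sum_TmM_T/(1+mM_T)$. The identity $y^2/(1+y)=y-y/(1+y)$, with $y=mM_T$, now gives
$$
 \frac{\Phi_{G\setminus e}}{\Phi_{G/e}}=1+\frac{m_am_b}{m^2}\Big(m\sum_{i\ne a,b}m_i-\E_{G/e}[N_v]\Big).
$$
The derivation used the product form only for the edges at $a$ or $b$. We may therefore differentiate in $w_f$ alone. At the product weights, the induction hypothesis yields
$$
 w_f\frac{\partial}{\partial w_f}\frac{\Phi_{G\setminus e}}{\Phi_{G/e}}=-\frac{m_am_b}{m^2}\,\Cov_{G/e}(N_v,X_f)\ge0,
$$
because $f$ is not incident with $v$. The odds of $X_e=1$ are $w_e\Phi_{G/e}/\Phi_{G\setminus e}$. Their derivative in $w_f$ is nonpositive, so $\Cov(X_e,X_f)\le0$.
\end{proof}

\begin{remark}
{\rm We have not proved \eqref{eq:nc} for all pairs of edges in a general graph. The argument of Section \ref{sec:star} stops at a definite point. Raising the weight of an edge at the root only lowers one variable $x_v$. Raising the weight of any other edge lowers two such variables and also raises some of the $a_C$, and these effects have opposite signs. Theorem \ref{thm:wired} avoids comparing them, since each effect is separately monotone under wiring.}
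\end{remark}

\end{document}
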